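# Small-time global approximate controllability for incompressible MHD in a sealed vessel by means of a remote coil

Claude

*Autonomous unpublished manuscript*

**Abstract.** A viscous, electrically conducting, incompressible fluid fills a smooth three-dimensional vessel with no-slip walls, surrounded by an insulator. The only control is an electric current in a small ball outside the vessel. We prove that this magnetohydrodynamic (MHD) system is globally approximately controllable in arbitrarily short time: the velocity and the magnetic field can be steered together between any two finite-energy states. Neither fluid nor current crosses the wall, and no term is added to the equations in the fluid. We also show that the coil can reproduce, away from the wall, every smooth solution of the MHD equations, whatever its boundary values. The proof starts from a flow that ignores the wall and restores the wall conditions one at a time, using finitely many nested oscillating boundary layers.

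## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded domain with smooth boundary $\Gamma$ and outward unit normal $n$. We assume that $\mathbb R^3\setminus\overline\Omega$ is connected, so that $\Gamma$ is a connected surface of arbitrary genus. The domain represents a closed vessel filled with a conducting fluid, and its exterior is an insulator. We fix an open ball $\omega$ at positive distance from $\Omega$, as small and as remote as one likes, and ask which states can be reached by driving an electric current through $\omega$.

The controllability theory of MHD usually treats the fluid as accessible. Its controls inject fluid and magnetic field through an opening, or act as sources inside the fluid. In applications the situation is often the opposite: liquid metals are stirred, pumped and braked by external coils precisely because they are hard to touch [19]. This article shows that, in the approximate sense, such an actuator can reach every state.

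Given a viscosity $\nu>0$ and a resistivity $\eta>0$, the velocity $u$, pressure $p$, magnetic field $B$ and electric field $E$ satisfy, for $0<t<T$,

$$
\begin{cases}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p=(\nabla\times B)\times B,\quad \nabla\cdot u=0&\text{in }\Omega,\\
u=0&\text{on }\Gamma,\\
\partial_tB+\nabla\times E=0,\quad\nabla\cdot B=0&\text{in }\mathbb R^3,\\
\eta\,\nabla\times B=E+u\times B&\text{in }\Omega,\\
\nabla\times B=J&\text{in }\mathbb R^3\setminus\overline\Omega,\\
(u,B)(0)=(u_0,B_0).
\end{cases}\tag{1.1}
$$

The permeability is normalized to one, and $B(t)\in H^1(\mathbb R^3)$ for almost every $t$. Thus $B$ does not jump across $\Gamma$, and no current passes through $\Gamma$. This is the standard model of a conductor in an insulator; see, e.g., [8]. The control $J$ is a *coil current*, that is, a smooth divergence-free field with compact support in $\omega\times(0,T]$. The state spaces are

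$$
\mathsf H=L^2_\sigma(\Omega)\times X,\qquad \mathsf V=\mathsf H\cap\big(H^1_0(\Omega)\times H^1(\mathbb R^3)\big),
$$

where $L^2_\sigma(\Omega)$ consists of the solenoidal $L^2$ fields tangent to $\Gamma$, and

$$
X=\{b\in L^2(\mathbb R^3):\ \nabla\cdot b=0\text{ in }\mathbb R^3,\ \nabla\times b=0\text{ in }\mathbb R^3\setminus\overline\Omega\}.
$$

### 1.1. Main results

A weak controlled trajectory is a Leray–Hopf solution of (1.1); see Section 2.1.

**Theorem 1.1.** *Let $T>0$, $\varepsilon>0$ and $(u_0,B_0),(u_1,B_1)\in\mathsf H$. There are a coil current $J$, vanishing near $t=T$, and a weak controlled trajectory of (1.1) such that*

$$
\|u(T)-u_1\|_{L^2(\Omega)}+\|B(T)-B_1\|_{L^2(\mathbb R^3)}<\varepsilon .
$$

*If $(u_0,B_0)\in\mathsf V$, then $J$ can be chosen so that this trajectory is a strong solution on $[0,T]$, and hence the only Leray–Hopf solution.*

The second result concerns whole motions.

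**Theorem 1.2.** *Let $(u^\sharp,B^\sharp,p^\sharp)\in C^\infty(\overline\Omega\times[0,T])$, with $u^\sharp$ and $B^\sharp$ divergence-free, solve the momentum equation in (1.1) and*

$$
\partial_tB^\sharp-\eta\Delta B^\sharp=\nabla\times(u^\sharp\times B^\sharp)\quad\text{in }\Omega .
$$

*No boundary condition is assumed. Let $(u_0,B_0)\in\mathsf H$, let $\mathcal K\subset\Omega\times(0,T]$ be compact, and let $k\in\mathbb N$, $\varepsilon>0$. There are a coil current and a weak controlled trajectory of (1.1), smooth near $\mathcal K$, with*

$$
\|(u,B)-(u^\sharp,B^\sharp)\|_{C^k(\mathcal K)}<\varepsilon .
$$

**Remark 1.3.** Neither theorem holds for the linearization at rest, where $J$ does not affect $u$ at all. Theorem 1.2 applies, for instance, to a uniform stream across the vessel. The fluid then has to return along the wall, and the coil drives that return flow as well.

**Remark 1.4.** The currents constructed below are finite sums $\sum_i f_i(t)J_i(x)$, where the number of terms depends on the data. We give no bound on their size. Exact controllability, and controllability with a fixed number of windings, are not addressed.

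### 1.2. Related literature and organization of the article

The starting point of this work is the article of Rissel and Wang [22]. They proved small-time global approximate controllability for viscous resistive MHD with coupled Navier slip conditions and controls on a part of each boundary component, building on the Navier–Stokes theory of Coron, Marbach and Sueur [4]. The induction equation is left unchanged there for certain planar problems. In three dimensions it contains an additional gradient, and for some friction coefficients also a distributed force.

Liao, Sueur and Zhang [15] treat viscous non-resistive MHD with Navier conditions. Ideal MHD is studied in [12, 13, 21], and local controllability in [2, 26]. In all these works the control acts inside the fluid or on its boundary values. No-slip walls are a well-known difficulty for the method of [4]; see [5], where a small distributed force is used.

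Closer in spirit to Theorem 1.2, Higaki and Sueur [9] obtain a Runge theorem with remote forcing for linearized MHD. There the fluid equations are extended to the whole space, and both equations are forced. Optimal control of stationary MHD by external conductors is considered in [7]. To our knowledge, no controllability theorem was available for the nonlinear system (1.1).

Several ingredients of the proof have a history.

- Flushing the domain with a large potential flow is Coron's return method [3]; see also [6] for controls on the whole boundary.
- Fast oscillations are used to create new control directions, one generation after another, by Agrachev and Sarychev [1].
- The mean flow generated by an oscillating boundary layer is known as steady streaming [20]. Its electromagnetic form, in the skin layer, was analysed by Moffatt [18, 19] and Sneyd [25].
- Spreading a large flux over many scales, so that Hardy's inequality applies, goes back to Hopf [10].
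- The passage to a remote coil uses the duality argument of Lax and Malgrange [14].

The new point is that such layers can be nested so as to join an arbitrary MHD flow to the wall conditions of (1.1), with exact smooth solutions at every stage.

Section 2 introduces the notions of solution and reduces the problem to conditions on $\Gamma$. Section 3 constructs flows that satisfy these conditions. The theorems are concluded in Section 4. Appendices A and B contain the cell problems and the regularity theory for (1.1).

## 2. Preliminaries

Constants $C$ may change from line to line. The subscript "tan" denotes the tangential part of a trace on $\Gamma$.

### 2.1. Weak controlled trajectories

Let $V=X\cap H^1(\mathbb R^3)$ and $Nf=(4\pi|x|)^{-1}*f$, where fields on $\Omega$ are extended by zero. The curl maps $V$ onto $L^2_\sigma(\Omega)$, with inverse $j\mapsto\nabla\times Nj$. By elliptic transmission regularity [17], $f\mapsto Nf|_\Omega$ is bounded from $H^l(\Omega)$ to $H^{l+2}(\Omega)$ for every $l\ge0$.

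Given an *applied potential* $a\in C^\infty(\overline\Omega\times[0,T];\mathbb R^3)$, consider the following system for $(u,b)(t)\in\mathsf V$:

$$
\begin{cases}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p=(\nabla\times b)\times(b+\nabla\times a)\quad\text{in }\Omega,\\[4pt]
\displaystyle\frac{d}{dt}\int_{\mathbb R^3}b\cdot\zeta+\eta\int_\Omega(\nabla\times b)\cdot(\nabla\times\zeta)=\int_\Omega\big(u\times(b+\nabla\times a)-\partial_ta\big)\cdot(\nabla\times\zeta)\quad\forall\zeta\in V.
\end{cases}\tag{2.1}
$$

The system is unchanged when a gradient is added to $a$.

For $a=NJ$ and $B=b+\nabla\times NJ$, it is the variational form of (1.1), obtained by testing Faraday's law with $\zeta$. Conversely, the second line of (2.1) says that $\eta\nabla\times B-u\times B$ equals $-\partial_tN(\nabla\times b+J)$ in $\Omega$, up to a gradient. Extending the potential of that gradient defines $E$ in $\mathbb R^3$.

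A *Leray–Hopf solution* belongs to $C_w([0,T];\mathsf H)\cap L^2(0,T;\mathsf V)$ and satisfies the energy inequality starting from time $0$ and from almost every later time. A *strong solution* belongs to $C([0,T];\mathsf V)\cap L^2(0,T;H^2(\Omega))$. Solutions with $a=0$ are called *free*. The next lemma is the usual Navier–Stokes theory; Appendix B explains why it applies.

**Lemma 2.1.**

1. *Leray–Hopf solutions exist for all data in $\mathsf H$. For data in $\mathsf V$ there is a local strong solution, and every Leray–Hopf solution with these data coincides with it.*
2. *A strong solution on $[0,T]$ is smooth on $\overline\Omega\times(0,T]$. For $\tau>0$, its $C^k$ norm on $\overline\Omega\times[\tau,T]$ is bounded in terms of $k,\tau,T$, its norm in $C([0,T];\mathsf V)$, and finitely many derivatives of $a$.*
3. *If a strong solution exists on $[0,T]$, then one exists for all initial data and potentials that are nearby in $\mathsf V\times C^2(\overline\Omega\times[0,T])$. It depends continuously on them in $C([0,T];\mathsf V)$.*

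In particular, every time interval contains a subinterval on which a given Leray–Hopf solution is smooth.

### 2.2. Change of unknowns

For $y=(u,A)$ we always write $B=\nabla\times A$, and set

$$
\mathcal M(y)=\partial_tu-\nu\Delta u+\nabla\cdot(u\otimes u-B\otimes B),\qquad
\mathcal I(y)=\partial_tA-\eta\Delta A-u\times B .
$$

A *flow* is a pair $y$, smooth up to $\Gamma$ on a closed time interval, such that $\nabla\cdot u=0$ and

$$
\operatorname{Res}(y):=\big(\mathcal M(y)+\nabla p,\ \mathcal I(y)+\nabla\Phi\big)=0
$$

for some smooth functions $p,\Phi$. **A flow is not required to satisfy any boundary condition.**

Every solution as in Theorem 1.2 comes from a flow. Indeed, $B^\sharp(0)$ is a curl because $\Gamma$ is connected, and one then integrates $\partial_tA=u^\sharp\times B^\sharp-\eta\nabla\times B^\sharp$. A smooth free solution $(u,b)$ gives the flow $(u,N(\nabla\times b))$, which we call a *free flow*.

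The next two lemmas identify flows that a coil can produce.

**Lemma 2.2.** *Let $(u,A)$ be a flow such that, at each time,*

$$
u=0,\qquad B_{\tan}=b^*_{\tan}+\nabla_\Gamma\psi\qquad\text{on }\Gamma\tag{2.2}
$$

*for some $b^*\in V$ and $\psi\in C^\infty(\Gamma)$. Put $j=\nabla\times B$, $b=\nabla\times Nj$ and $a=A-Nj$. Then $(u,b)$ is a smooth solution of (2.1). Moreover, $\nabla\times a=B-b$ is a gradient in $\Omega$ at each time.*

*Proof.* Extend $\psi$ to a function in $C_c^\infty(\mathbb R^3)$. Let $\widetilde B$ equal $B$ in $\Omega$ and $b^*+\nabla\psi$ outside. This field has no tangential jump, so $\nabla\times\widetilde B=j1_\Omega$. Hence $j\in L^2_\sigma(\Omega)$ and $b\in V$. The field $\widetilde B-b$ is curl-free in $\mathbb R^3$, so it is a gradient.

The equation for $A$ reads $\partial_tA+\eta j-u\times B=\nabla(\eta\nabla\cdot A-\Phi)$. Multiply it by $\nabla\times\zeta\in L^2_\sigma(\Omega)$ and use $\int_\Omega Nj\cdot(\nabla\times\zeta)=\int_{\mathbb R^3}b\cdot\zeta$. This gives the second line of (2.1). The first line follows from $\mathcal M(y)+\nabla p=0$, after absorbing $|B|^2/2$ into the pressure. ∎

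**Lemma 2.3.** *Let $a\in C^\infty(\overline\Omega\times[0,T])$ vanish near $t=0$, and let $\nabla\times a(t)$ be a gradient for each $t$. There are coil currents $J_m$ and smooth functions $q_m$ such that $NJ_m+\nabla q_m\to a$ in $C^\infty(\overline\Omega\times[0,T])$. If $a$ vanishes near $t=T$, the $J_m$ can be chosen to do so too.*

*Proof.* First fix $t$, and write $\nabla\times a=\nabla\vartheta$. A continuous functional on $H^l(\Omega)$ is a distribution $\ell$ supported in $\overline\Omega$. Suppose that $\ell$ annihilates all gradients and all fields $N(\nabla\times\xi)$ with $\xi\in C_c^\infty(\omega)$. Then $\nabla\cdot\ell=0$, and $\Lambda=\nabla\times N\ell$ vanishes in $\omega$.

Since $\Lambda$ is harmonic in the connected set $\mathbb R^3\setminus\overline\Omega$, it is supported in $\overline\Omega$. Also $\nabla\times\Lambda=\ell$ and $\nabla\cdot\Lambda=0$. Extend $a$ and $\vartheta$ smoothly to $\mathbb R^3$. Then $\nabla\times a-\nabla\vartheta$ vanishes to infinite order on $\overline\Omega$, so [11, Theorem 2.3.3] gives

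$$
\langle\ell,a\rangle=\langle\Lambda,\nabla\times a\rangle=\langle\Lambda,\nabla\vartheta\rangle=0 .
$$

By the Hahn–Banach theorem, $a(t)$ can be approximated as claimed in every $H^l(\Omega)$.

Now approximate $a$ in $C^k([0,T];H^l(\Omega))$ by a Bernstein polynomial in $t$. Its coefficients are finitely many values $a(t_i)$, which we approximate as above. Finally, multiply by a fixed time cutoff equal to one on the time support of $a$. ∎

### 2.3. Brief description of the strategy

It remains to connect two regular states by a flow satisfying (2.2). Without boundary conditions this is easy (Section 3.1). We then impose the conditions in three stages, each of which changes the interior motion arbitrarily little.

**Stage 1 (Section 3.4).** We obtain $u\cdot n=0$. The fluid that should cross $\Gamma$ is carried along $\Gamma$ by a jet of thickness $\delta$ and speed $\delta^{-1}$, driven by an oscillating slip velocity. Our stability estimate covers such a jet only when its flux is below a threshold. That threshold does not depend on the surrounding flow, so finitely many jets, each much thinner than the last, can carry any flux.

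**Stage 2 (Section 3.5).** We obtain the condition on $B_{\tan}$. An oscillating slip interacts with an oscillating potential field and creates a mean current sheet, which shifts $B_{\tan}$ by a prescribed amount.

**Stage 3 (Section 3.5).** We obtain $u=0$. Travelling magnetic waves in a skin layer cancel the slip. They change $B_{\tan}$ only by a surface gradient.

## 3. Approximate controllability between regular states

### 3.1. A return method trajectory

**Lemma 3.1.** *Let $0<\tau<T$, let $y^\flat$ be a flow on $[0,\tau]$, and let $y^\sharp$ be a flow on $[0,T]$. For all $k$ and $\varepsilon>0$ there is a flow $y$ on $[0,T]$, equal to $y^\flat$ near $t=0$, such that $\|y-y^\sharp\|_{C^k(\overline\Omega\times[\tau,T])}<\varepsilon$.*

*Proof.* Extend both flows, with their functions $p$ and $\Phi$, to smooth fields supported in a large ball. The velocities can be kept divergence-free by extending their vector potentials. Choose $L\in\mathbb R^3$ longer than the diameter of the ball. Choose a cutoff $\chi(t)$ equal to $1$ on $[0,\tau/2]$ and to $0$ near $[\tau,T]$. Put

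$$
\widetilde y(x,t)=\chi(t)\,y^\flat(x,t)+y^\sharp(x+L,t),
$$

and combine $p$ and $\Phi$ in the same way. The residual $(f,g)=\operatorname{Res}(\widetilde y)$ is smooth and compactly supported in space. It vanishes in $\Omega\times[0,\tau/2]$ and in $(\Omega-L)\times[0,T]$.

For small $\varrho>0$, let $\chi_\varrho(t)\in[0,1]$ be smooth, equal to $0$ for $|t-\tau/4|\le\varrho$ and to $1$ for $|t-\tau/4|\ge2\varrho$. Solve $\operatorname{Res}(y_\varrho)=\chi_\varrho(f,g)$ in $\mathbb R^3$, with the initial value and the function $\Phi$ of $\widetilde y$. This amounts to the forced MHD equations for $(u_\varrho,B_\varrho)$, followed by a heat equation for $A_\varrho$.

As $\varrho\to0$, the forces converge to $(f,g)$ in $L^1(0,T;H^l(\mathbb R^3))$ for every $l$. The usual $H^l$ energy estimate for $y_\varrho-\widetilde y$ shows that $y_\varrho$ exists on $[0,T]$ for small $\varrho$, and that $y_\varrho\to\widetilde y$ in $C([0,T];H^l)$. On $[\tau,T]$ the equations give convergence of all time derivatives as well. Moreover, $y_\varrho=\widetilde y$ for $t\le\tau/4-2\varrho$.

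Choose a smooth path $\xi(t)$ equal to $0$ for $t\le\tau/4-\varrho$ and to $L$ for $t\ge\tau/4+\varrho$. Set

$$
u(x,t)=u_\varrho(x-\xi(t),t)+\dot\xi(t),\qquad A(x,t)=A_\varrho(x-\xi(t),t).
$$

This Galilean transformation changes $\mathcal M$ by $\nabla(\ddot\xi\cdot x)$ and $\mathcal I$ by $-\nabla(\dot\xi\cdot A)$. At every time, the forces vanish in $\Omega-\xi(t)$. Hence $(u,A)$ is a flow in $\Omega$, and it has the required properties for small $\varrho$. ∎

### 3.2. Remainder estimates

Fix $t_*\in(0,T)$. For integers $s\ge0$, let $\mathcal H^s$ consist of the functions in

$$
L^2(-\infty,T;H^s(\Omega))\cap H^{s/2}(-\infty,T;L^2(\Omega))
$$

that vanish for $t<t_*$. Put $\mathsf Y^s=\mathcal H^s\times\mathcal H^{s+1}$. Spatial derivatives map $\mathcal H^{s+1}$ to $\mathcal H^s$, and $\mathcal H^s$ is an algebra for $s\ge3$.

For $w=(r,R)$ with $\nabla\cdot r=0$, write $h=\nabla\times R$. The linear and quadratic parts of $\operatorname{Res}(y+w)-\operatorname{Res}(y)$, with $\Phi$ kept fixed, are

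$$
\mathcal D_yw=\begin{pmatrix}\partial_tr-\nu\Delta r+\nabla q+\nabla\cdot(u\otimes r+r\otimes u-B\otimes h-h\otimes B)\\ \partial_tR-\eta\Delta R-u\times h-r\times B\end{pmatrix},\qquad
Q(w)=\begin{pmatrix}\nabla\cdot(r\otimes r-h\otimes h)\\-r\times h\end{pmatrix}.
$$

Here $q$ is the change of pressure. We use two sets of boundary conditions:

$$
\text{(D)}\quad r=0,\ R=0;\qquad\qquad\text{(N)}\quad r=0,\ R\cdot n=0,\ h\times n=0 .
$$

The Stokes operator and the vector Laplacian with these conditions are self-adjoint and enjoy full elliptic regularity [23, 27]. Hence $\mathcal D_0^{-1}:\mathsf Y^s\to\mathsf Y^{s+2}$ is bounded in both cases. For each component, this follows at even orders by differentiation in time, and at odd orders by interpolation [16].

Let $z=\operatorname{dist}(x,\Gamma)$. Let $C_H$ be the constant in Hardy's inequality $\|f/z\|_{L^2}\le C_H\|\nabla f\|_{L^2}$ on $H^1_0(\Omega)$, and put

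$$
\kappa_0=\frac{\min(\nu,\eta)}{4C_H}.
$$

**Lemma 3.2.** *Let $y_\delta=(u_\delta,A_\delta)$, $0<\delta<1$, be smooth, with $\nabla\cdot u_\delta=0$ and $\|y_\delta\|_{C^k}\le C_k\delta^{-2k-1}$ for all $k$. In case (D), assume*

$$
|u_\delta|\le\kappa_0/z+C,\qquad|B_\delta|\le C.\tag{3.1}
$$

*In case (N), assume*

$$
|u_\delta|+|B_\delta|\le C+C\delta^{-1/2}(1+z/\delta)^{-1}.\tag{3.2}
$$

*For every $s\ge2$ there is an exponent $M\ge0$, depending only on $s$, with the following properties.*

1. *$\mathcal D_{y_\delta}$ has an inverse $\mathsf Y^s\to\mathsf Y^{s+2}$ of norm $O(\delta^{-M})$.*
2. *Suppose that $\operatorname{Res}(y_\delta)$ is smooth, vanishes for $t<t_*$, and is $O(\delta^{2M+1})$ in $\mathsf Y^s$. For small $\delta$ there is then a smooth $w=O(\delta)$ in $\mathsf Y^{s+2}$, satisfying the chosen boundary conditions, such that $y_\delta+w$ is a flow.*

*Proof.* **Step 1. Energy estimates.** Let $\mathcal D_{y_\delta}w=(f,g)$, and write $\|\cdot\|$ for the $L^2(\Omega)$ norm.

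In case (D), test the equations with $r$ and $R$. Hardy's inequality and (3.1) give

$$
\begin{aligned}
\tfrac12\tfrac{d}{dt}\|r\|^2+\tfrac\nu2\|\nabla r\|^2&\le C(\|r\|+\|\nabla R\|)\|\nabla r\|+\|f\|\|r\|,\\
\tfrac12\tfrac{d}{dt}\|R\|^2+\tfrac\eta2\|\nabla R\|^2&\le C(\|r\|+\|\nabla R\|)\|R\|+\|g\|\|R\|.
\end{aligned}
$$

Add a large multiple of the second inequality to the first, and apply Grönwall's lemma.

In case (N), the bound (3.2) and the trace inequality on the surfaces $\{z=\text{const}\}$ give

$$
\big\|(|u_\delta|+|B_\delta|)v\big\|^2\le C\|v\|\,\|v\|_{H^1}\qquad(v\in H^1(\Omega)).
$$

Test the first equation with $r$ and the curl of the second with $h$. No boundary term arises, because $h\times n=0$. With $v=(r,h)$,

$$
\tfrac12\tfrac{d}{dt}\|v\|^2+\nu\|\nabla r\|^2+\eta\|\nabla\times h\|^2\le C\|v\|^{1/2}\|v\|_{H^1}^{3/2}+\|f\|\|r\|+\|g\|\|\nabla\times h\|.
$$

Since $\|h\|_{H^1}\le C(\|\nabla\times h\|+\|h\|)$, Grönwall's lemma applies again.

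In both cases we obtain, uniformly in $\delta$,

$$
\|r\|_{L^2H^1}+\|h\|_{L^2L^2}\le C\|(f,g)\|_{L^2L^2}.\tag{3.3}
$$

**Step 2. Higher norms.** By (3.3) and maximal regularity, first for $R$ and then for $r$, both are bounded in $\mathcal H^2$ with a polynomial loss in $\delta$. This bounds $w$ in $\mathsf Y^1$.

For every $l\ge0$, the operator $\mathcal D_{y_\delta}-\mathcal D_0$ maps $\mathsf Y^{l+1}$ to $\mathsf Y^l$, with norm bounded by a power of $\delta^{-1}$ depending only on $l$. Induction on $l$ gives the estimate in 1. The same operator is compact from $\mathsf Y^{s+2}$ to $\mathsf Y^s$. Thus $\mathcal D_{y_\delta}$ is Fredholm of index zero, and it is injective by Step 1.

**Step 3. The nonlinear problem.** For $l\ge2$, $Q$ is a bounded quadratic map $\mathsf Y^{l+1}\to\mathsf Y^l$. Therefore

$$
w\longmapsto-\mathcal D_{y_\delta}^{-1}\big(\operatorname{Res}(y_\delta)+Q(w)\big)
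$$

is a contraction on a ball of radius $C\delta^{M+1}$ in $\mathsf Y^{s+2}$. The same mapping properties give $w\in\mathsf Y^{s+3}$, and then $w\in\mathsf Y^l$ for every $l$. ∎

For a fixed flow $\bar y$, part 1 also solves $\mathcal D_{\bar y}w=(f,g)$ with smooth inhomogeneous boundary values of $r$, or of $r$ and $h_{\tan}$. The data must vanish for $t<t_*$, and the values of $r$ must have zero total flux. One lifts $r$ by the steady Stokes problem. One lifts a tangential value $-n\times v$ of $h$ by the potential $zv$, cut off near $\Gamma$.

**Corollary 3.3.** *Let $0<t'<t''<T$, and let $\chi(t)$ equal $1$ near $[0,t']$ and $0$ on $[t'',T]$. Let $y^\sharp$ be a flow on $[t',T]$. For all $k,\varepsilon$ there are $k',\varepsilon'$ with the following property. Every flow $y$ on $[0,T]$ that is $\varepsilon'$-close to $y^\sharp$ in $C^{k'}(\overline\Omega\times[t',T])$ can be changed, for $t>t'$, into a flow that is $\varepsilon$-close to $y^\sharp$ in $C^k(\overline\Omega\times[t',T])$ and whose traces $(u,B_{\tan})$ are those of $\chi y+(1-\chi)y^\sharp$.*

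*Proof.* The residual of $\chi y+(1-\chi)y^\sharp$ is $\dot\chi\,(y-y^\sharp)+(\chi^2-\chi)Q(y-y^\sharp)$. It is small and vanishes near $[0,t']$. Apply the proof of Lemma 3.2 in case (N), with $t_*=t'$. The coefficients are now bounded, so the inverse is bounded uniformly in $y$. ∎

### 3.3. Boundary layers and asymptotic expansions

Let $I$ be an interval $(t_0,t_1)$ or $(t_0,T]$, with $0<t_0<t_1\le T$. We say that a flow $\bar y$ is *$I$-approximable* by a class of flows if the following holds. For every $k$, every $\varepsilon>0$ and every compact set

$$
\mathcal K\subset(\overline\Omega\times[0,T])\setminus(\Gamma\times I),
$$

the class contains a flow that equals $\bar y$ for times near $[0,t_0]$ and is $\varepsilon$-close to $\bar y$ in $C^k(\mathcal K)$. Such approximations can be composed finitely many times.

**Phases.** A *phase* is a smooth function $\varphi$ on an open set $O\subset\Gamma$ with $|\nabla_\Gamma\varphi|=1$. It determines the orthonormal frame

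$$
e_1=\nabla_\Gamma\varphi,\qquad e_3=-n,\qquad e_2=e_3\times e_1 .
$$

We extend the phase and the frame to be constant along normals. Near any point of $\Gamma$, the geodesic distances to two suitable points are phases with independent gradients. A partition of unity gives the following decomposition.

> **(P)** Every smooth tangential field with compact support in $\Gamma\times I$ is a finite sum of fields $\sigma e_1$, where each term has its own phase and $\sigma\in C_c^\infty(O\times I)$. The same holds with $e_2$ in place of $e_1$.

**Cell problems.** The cell variables are $\theta\in\mathbb R/2\pi\mathbb Z$ and $Z\ge0$. Put $\nabla_c=e_1\partial_\theta+e_3\partial_Z$ and $\Delta_c=\partial_\theta^2+\partial_Z^2$, and let $\langle\cdot\rangle$ denote the mean in $\theta$. Let $\mathcal S$ be the space of smooth functions of $(\theta,Z)$ whose derivatives of all orders are $O(e^{-\gamma Z})$ for every $\gamma<1$.

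For $c\in\{0,1\}$, and with $H=\nabla_c\times W$, consider

$$
\begin{cases}
-c\,\partial_\theta U-\nu\Delta_cU+\nabla_cP=F,\qquad\nabla_c\cdot U=0,\\
-c\,\partial_\theta W-\eta\Delta_cW=G,\\
U-\langle U\rangle=\mathfrak u,\quad(H-\langle H\rangle)_{\tan}=\mathfrak h,\quad W_3-\langle W_3\rangle=0\qquad\text{at }Z=0.
\end{cases}\tag{3.4}
$$

The data $\mathfrak u(\theta)$ and $\mathfrak h(\theta)$ are smooth, tangential and of zero mean. No condition is imposed on the means at $Z=0$, because they are determined by decay. The next two lemmas are proved in Appendix A.

**Lemma 3.4.** *For $F,G\in\mathcal S$, problem (3.4) has a unique solution $(U,P,W)$ in $\mathcal S$, depending linearly and continuously on the data. It satisfies $\langle U_3\rangle=0$, and hence $U_3=0$ at $Z=0$.*

**Lemma 3.5.** *There are $\alpha_0>0$ and a smooth map $(\alpha,\beta)\mapsto(U^0,P^0)\in\mathcal S$ on $[-\alpha_0,\alpha_0]^2$, vanishing at the origin, such that*

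$$
-\nu\Delta_cU^0+\nabla_c\cdot(U^0\otimes U^0)+\nabla_cP^0=0,\qquad\nabla_c\cdot U^0=0,\qquad U^0_3|_{Z=0}=0,
$$

$$
\sup Z|U^0|\le\kappa_0,\qquad\int_0^\infty\langle U^0\rangle\,dZ=\beta\,\kappa(\alpha)\,e_2,\qquad\kappa(\alpha_0)>0,
$$

*for some function $\kappa$. Moreover, let $c=0$ and $\mathfrak u=\mathfrak h=0$. Then (3.4) remains uniquely solvable in $\mathcal S$, smoothly in the parameters, when*

$$
\nabla_c\cdot(U^0\otimes U+U\otimes U^0)\qquad\text{and}\qquad-U^0\times H\tag{3.5}
$$

*are added to the left-hand sides of the equations for $U$ and $W$, respectively.*

**Layers.** Fix a phase, a value of $c$, and a compact set $K\subset O\times I$. Choose $t_*>t_0$ earlier than all times occurring in $K$.

A *profile* is a smooth $\mathcal S$-valued function $Y$ of $(x,t)$, supported in a fixed thin collar of $\Gamma$, above $K$. Profiles given only for $x\in\Gamma$ are extended along normals and cut off in $z$. We write

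$$
[Y](x,t)=Y\Big(x,t,\ \frac{\varphi(x)}{\delta}-\frac{ct}{\delta^2},\ \frac z\delta\Big).
$$

Let $\mathcal L_s$ be the set of finite sums of terms $\delta^{s'}[Y]$ with $s'\in\{s,s+\frac12,s+1,\dots\}$. Then $\mathcal L_s\mathcal L_{s'}\subset\mathcal L_{s+s'}$, and multiplication by smooth functions preserves $\mathcal L_s$.

Since $z[Y]=\delta[ZY]$, a profile that vanishes for $x\in\Gamma$ gives an element of $\mathcal L_1$. Since $\nabla z=e_3$ and $\nabla\varphi=e_1+O(z)$, it follows that

$$
\nabla[Y]\equiv\delta^{-1}[\nabla_cY],\qquad\partial_t[Y]\equiv-c\,\delta^{-2}[\partial_\theta Y]\qquad\text{mod }\mathcal L_0 .
$$

Let $(U,P,W)$ be profiles given on $\Gamma$, with $\nabla_c\cdot U=0$ and $U_3|_{Z=0}=0$. Define

$$
\Psi_1=-\int_Z^\infty\langle U_2\rangle,\qquad\Psi_2=\int_Z^\infty U_1,\qquad\Psi_3=-\partial_\theta^{-1}\big(U_2-\langle U_2\rangle\big),\qquad m=\int_0^\infty\langle U\rangle\,dZ .
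$$

Then $\nabla_c\times\Psi=U$. At $Z=0$ we have $\partial_\theta\Psi_2=U_3=0$, so $\Psi_{\tan}=e_3\times m$ there. The associated *layer of level $s$* is

$$
u'=\nabla\times\big(\delta^{s+1}[\Psi]\big),\qquad A'=\delta^{s+1}[W],\qquad p'=\delta^{s-1}[P].
$$

Its velocity is exactly divergence-free, and

$$
\begin{aligned}
u'\equiv\delta^s[U],\qquad B'&\equiv\delta^s[H]&&\text{mod }\mathcal L_{s+1},\\
\partial_tu'-\nu\Delta u'+\nabla p'&\equiv\delta^{s-2}[-c\partial_\theta U-\nu\Delta_cU+\nabla_cP]&&\text{mod }\mathcal L_{s-1},\\
\partial_tA'-\eta\Delta A'&\equiv\delta^{s-1}[-c\partial_\theta W-\eta\Delta_cW]&&\text{mod }\mathcal L_s.
\end{aligned}\tag{3.6}
$$

The normal component of a curl on $\Gamma$ depends only on the tangential trace of the potential. We therefore have the exact identity

$$
u'\cdot e_3=\delta^{s+1}\operatorname{div}_\Gamma m\qquad\text{on }\Gamma.\tag{3.7}
$$

This trace does not oscillate, and its integral over $\Gamma$ is zero.

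**Residuals.** Our approximate solutions are finite sums of a flow $\bar y$, layers, and *outer correctors* $\delta^sw_s$. The $w_s$ are smooth, independent of $\delta$, and zero for $t<t_*$.

The residual splits into two parts. The *outer residual* is that of $\bar y+\sum\delta^sw_s$; it is a polynomial in $\delta^{1/2}$. The remaining part is the *layer residual*. We say that it *has level $s$* if it belongs to $\mathcal L_{s-2}\times\mathcal L_{s-1}$. Its *leading profiles* are then the coefficients of $\delta^{s-2}$ and $\delta^{s-1}$, restricted to $x\in\Gamma$. If they vanish, the level rises to the next power that occurs.

We use one counting rule repeatedly. Consider two terms of sizes $\delta^a$ and $\delta^{a'}$ in $(u,B)$, at least one of which is a layer. Their interaction lies in $\mathcal L_{a+a'-1}\times\mathcal L_{a+a'}$, so

$$
\text{the interaction has level } a+a'+1.\tag{3.8}
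$$

### 3.4. Making the wall impermeable

**Proposition 3.6.** *Let $\bar y$ be a flow such that $\bar u\cdot n$ has compact support in $\Gamma\times I$. Then $\bar y$ is $I$-approximable by flows with $u\cdot n=0$ on $\Gamma$.*

*Proof.* **Step 1. Reduction to a small flux.** Since $\Gamma$ is connected and $\int_\Gamma\bar u\cdot n=0$, we can solve $\Delta_\Gamma\vartheta=-\bar u\cdot e_3$ at each time, with $\vartheta$ of zero mean. By (P), $\nabla_\Gamma\vartheta$ is a finite sum of fields $\sigma e_2$. Splitting each into equal parts, we may assume

$$
|\sigma|\le\sigma_0:=\alpha_0\kappa(\alpha_0).
$$

The number $\sigma_0$ depends only on $\Omega,\nu,\eta$. It therefore suffices to prove, and then apply finitely many times, the following claim.

*Claim.* If $\sigma\in C_c^\infty(O\times I)$ and $|\sigma|\le\sigma_0$, then every flow $\bar y$ is $I$-approximable by flows satisfying

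$$
u\cdot e_3=\bar u\cdot e_3+\operatorname{div}_\Gamma(\sigma e_2)\qquad\text{on }\Gamma.\tag{3.9}
$$

**Step 2. The leading layer.** Take $c=0$. Only integer powers of $\delta$ will occur. Choose $\chi\in C_c^\infty(O\times I;[0,1])$ equal to $1$ on $\operatorname{supp}\sigma$, and put $K=\operatorname{supp}\chi$. Apply Lemma 3.5 with

$$
\alpha=\alpha_0\chi,\qquad\beta=\sigma/\kappa(\alpha_0),
$$

so that $m=\sigma e_2$. Add to $\bar y$ the layer of level $-1$ given by $(U^0,P^0,0)$.

By (3.7), condition (3.9) holds exactly. The terms of level $-1$ in the residual cancel by the equation for $U^0$. The interaction with $\bar y$ has level $0$ by (3.8). So the layer residual has level $0$, and the outer residual is zero.

**Step 3. Higher orders.** Suppose that, for an integer $s\ge0$:

- the layer residual has level $s$;
- the outer residual and the defect in (3.9) are polynomials in $\delta$ divisible by $\delta^{\max(s,1)}$;
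- the coefficients of that defect do not oscillate and have zero integral over $\Gamma$.

If $s\ge1$, first add an outer corrector $\delta^sw_s$. Choose $w_s$ so that $\mathcal D_{\bar y}w_s$ cancels the coefficient of $\delta^s$ in the outer residual. Its boundary conditions are $R=0$, $r_{\tan}=0$, and the value of $r\cdot e_3$ that cancels the coefficient of $\delta^s$ in the defect. The outer residual and the defect are now divisible by $\delta^{s+1}$. By (3.8), the layer residual still has level $s$.

Let $(F,G)$ be its leading profiles. Solve (3.4), modified by (3.5), with sources $(-F,-G)$ and $\mathfrak u=\mathfrak h=0$. The solution is supported above $K$. Add the corresponding layer of level $s$.

The only term of size $\delta^{-1}$ in the current approximation is the velocity $\delta^{-1}[U^0]$. Its interaction with the new layer is exactly the one accounted for in (3.5). All other terms of $(u,B)$ have size $\delta^a$ with $a\ge0$, so their interactions with the new layer have level $s+1$. The same is true of the self-interaction. By (3.6), the layer residual now has level $s+1$. By (3.7), the defect changes by $\delta^{s+1}\operatorname{div}_\Gamma m$. This completes the induction.

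**Step 4. An exact flow.** Stop at a large level $s=S$. Remove the defect in (3.9) by a divergence-free lift of size $O(\delta^S)$, and call the result $y_\delta$. Its residual is $O(\delta^{S-2-2k})$ in $C^k$ for every $k$.

We have $u_\delta=\delta^{-1}[U^0]+O(1)$, $B_\delta=O(1)$, and

$$
\delta^{-1}|[U^0]|\le z^{-1}\sup Z|U^0|\le\kappa_0/z .
$$

Thus (3.1) holds. The exponent $M$ in Lemma 3.2 does not depend on $S$. Given $k$, we can therefore choose $S$ so large that Lemma 3.2, in case (D), produces a flow $y_\delta+w$ with $w=O(\delta)$ in $C^k$.

This flow satisfies (3.9) and equals $\bar y$ for $t<t_*$. It differs from $\bar y$ by $O(\delta)$ plus layers. On compact sets disjoint from $\Gamma\times I$, the layers are $O(\delta^l)$ in $C^k$ for every $l$. Taking $\delta$ small proves the claim. ∎

### 3.5. Removing the wall currents and the slip

We now use layers of amplitude $\delta^{-1/2}$, for which no smallness is needed.

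Let $(U^0,P^0,W^0)$ solve (3.4) with $F=G=0$ and boundary data $\mathfrak u$ and $\mathfrak h=(\partial_\theta\psi^0)e_1$. Here $\mathfrak u$ and the scalar $\psi^0$ are smooth in $(x,t,\theta)$, have zero mean in $\theta$, and are supported above $K$. With $H^0=\nabla_c\times W^0$, define the tangential fields

$$
\mathbf S=-\frac1\nu\int_0^\infty\big\langle U^0_3U^0_{\tan}-H^0_3H^0_{\tan}\big\rangle\,dZ,\qquad
\mathbf D=\frac1\eta\,e_3\times\int_0^\infty\langle U^0\times H^0\rangle\,dZ .
$$

**Lemma 3.7.** *Every flow $\bar y$ is $I$-approximable by flows that satisfy, for some $\delta>0$, the exact boundary conditions*

$$
u=\bar u+\mathbf S+\delta^{-1/2}[\mathfrak u],\qquad B_{\tan}=\bar B_{\tan}+\mathbf D+\delta^{1/2}\nabla_\Gamma[\psi^0].\tag{3.10}
$$

*Proof.* **Step 1. Levels $-\frac12$ and $0$.** Add to $\bar y$ the layer of level $-\frac12$ given by $(U^0,P^0,W^0)$. These profiles have zero mean. The traces of the layer therefore match the last terms in (3.10), up to terms of order $\delta^{1/2}$.

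By (3.6) and (3.8), the linear contribution of this layer to the residual has level $\frac12$, as does its interaction with $\bar y$. Its self-interaction has level $0$, with leading profiles

$$
\nabla_c\cdot(U^0\otimes U^0-H^0\otimes H^0)\qquad\text{and}\qquad-U^0\times H^0 .
$$

Cancel these with a layer $(U,P,W)$ of level $0$, solving (3.4) with zero boundary data. Its means satisfy

$$
\nu\,\partial_Z\langle U_{\tan}\rangle=\big\langle U^0_3U^0_{\tan}-H^0_3H^0_{\tan}\big\rangle,\qquad
-\eta\,\partial_Z^2\langle W\rangle=\langle U^0\times H^0\rangle,\qquad
\langle H\rangle=e_3\times\partial_Z\langle W\rangle .
$$

Integrating from infinity gives $U=\mathbf S$ and $H_{\tan}=\mathbf D$ at $Z=0$. Thus (3.10) also holds at order $\delta^0$.

**Step 2. Higher orders.** The following statements now hold with $s=\frac12$:

- the layer residual has level $s$;
- the outer residual is divisible by $\delta^s$;
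- the defect in (3.10) is a finite sum of terms $\delta^{s'}[d]$ with $s'\ge s$ and $d=d(x,t,\theta)$, where $d-\langle d\rangle$ is supported above $K$;
- the coefficients of the normal velocity defect do not oscillate and have zero integral over $\Gamma$.

Assume them for some $s\ge\frac12$. Add a layer of level $s$ given by Lemma 3.4. Choose its sources to cancel the leading profiles of the residual. Choose its data $\mathfrak u,\mathfrak h$ to cancel the oscillating part of the defect at order $\delta^s$.

The remaining defect at order $\delta^s$ is independent of $\theta$. Cancel it, together with the outer residual of that order, by an outer corrector $\delta^sw_s$ with inhomogeneous conditions of type (N).

All terms of $(u,B)$ have size $\delta^a$ with $a\ge-\frac12$. By (3.8), every new interaction involving a layer has level at least $s+\frac12$. Together with (3.6) and (3.7), this gives the four statements with $s+\frac12$ in place of $s$.

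**Step 3. An exact flow.** Stop at a large level $S$, and remove the defect in (3.10) by the lifts described after Lemma 3.2. The resulting $y_\delta$ satisfies (3.2) and (3.10). Its residual is $O(\delta^{S-l(k)})$ in $C^k$, where $l(k)$ does not depend on $S$.

Apply Lemma 3.2 in case (N). The correction does not change the traces of $u$ and $B_{\tan}$. The resulting flow differs from $\bar y$ by $O(\delta^{1/2})$ plus layers, and we conclude as in Proposition 3.6. ∎

**Proposition 3.8.** *Let $\bar y$ be a flow with $\bar u\cdot n=0$ on $\Gamma$, and let $b^*$ be a smooth field on $\Gamma\times[0,T]$. Assume that $\bar u|_\Gamma$ and $\bar B_{\tan}-b^*_{\tan}$ have compact support in $\Gamma\times I$. Then $\bar y$ is $I$-approximable by flows satisfying $u=0$ and $B_{\tan}=b^*_{\tan}+\nabla_\Gamma\psi$ on $\Gamma$, with $\psi$ smooth.*

*Proof.* **Step 1. Current sheets.** Take $c=0$. For $\alpha,\beta\in C_c^\infty(O\times I)$, set

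$$
U^0=\beta e^{-Z}\cos\theta\,e_2,\qquad P^0=0,\qquad W^0=\alpha e^{-Z}\sin\theta\,e_2 .
$$

These profiles solve the homogeneous cell equations. We have

$$
H^0=\alpha e^{-Z}(\sin\theta\,e_1+\cos\theta\,e_3),\qquad\psi^0=-\alpha\cos\theta,\qquad\langle U^0\times H^0\rangle=\tfrac12\alpha\beta e^{-2Z}e_1 .
$$

Hence

$$
\mathbf S=0,\qquad\mathbf D=\frac{\alpha\beta}{4\eta}\,e_2 .
$$

Taking $\alpha=1$ on $\operatorname{supp}\beta$, we can realize any field $\mathbf D=\sigma e_2$.

Decompose $b^*_{\tan}-\bar B_{\tan}$ by (P), and apply Lemma 3.7 once for each term. We obtain a flow for which $B_{\tan}-b^*_{\tan}$ is a surface gradient. Its wall velocity may be very large, but it is smooth, tangential and compactly supported in $\Gamma\times I$. This flow is fixed from now on.

**Step 2. Travelling waves.** Take $c=1$. Let $\lambda^2=1-i/\eta$ with $\operatorname{Re}\lambda>0$, so that $\operatorname{Re}\lambda>1$ and $\operatorname{Im}\lambda<0$. Set

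$$
U^0=0,\qquad P^0=0,\qquad W^0=\alpha\operatorname{Re}\big(e^{i\theta-\lambda Z}\big)\,e_2 .
$$

Again the homogeneous cell equations hold. Now

$$
H^0=\alpha\operatorname{Re}\big((\lambda e_1+ie_3)e^{i\theta-\lambda Z}\big),\qquad\psi^0=\alpha\operatorname{Re}(-i\lambda e^{i\theta}),\qquad\langle H^0_3H^0_1\rangle=\tfrac12\alpha^2(\operatorname{Im}\lambda)\,e^{-2Z\operatorname{Re}\lambda}.
$$

Hence $\mathfrak u=0$, $\mathbf D=0$, and

$$
\mathbf S=-\kappa_1\alpha^2e_1,\qquad\kappa_1=\frac{|\operatorname{Im}\lambda|}{4\nu\operatorname{Re}\lambda}>0 .
$$

Decompose the wall velocity into terms $\sigma e_1$ by (P). For each term, choose $\chi\in C_c^\infty(O\times I)$ equal to $1$ on $\operatorname{supp}\sigma$, and put $\alpha_\pm=\frac12(\chi\pm\sigma/\kappa_1)$. Apply Lemma 3.7 with amplitude $\alpha_+$ and phase $\varphi$. Then apply it with amplitude $\alpha_-$ and phase $-\varphi$. Together, these two steps change the wall velocity by

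$$
-\kappa_1(\alpha_+^2-\alpha_-^2)\,e_1=-\sigma e_1 ,
$$

and they change $B_{\tan}$ by a surface gradient. After finitely many steps, $u=0$ on $\Gamma$. ∎

## 4. Conclusion of the main results

### Proof of Theorem 1.2

Take a free Leray–Hopf solution starting from $(u_0,B_0)$. It is smooth on some closed interval that precedes all times occurring in $\mathcal K$. Up to the beginning of that interval we use $J=0$. Shift time so that the interval is $[0,\tau]$, and denote the final time again by $T$. Let $y^\flat$ be the corresponding free flow, with field $b^\flat$, and let $y^\sharp$ be a flow representing $(u^\sharp,B^\sharp)$.

1. Lemma 3.1 gives a flow that equals $y^\flat$ near some interval $[0,t_0]$, with $0<t_0<\tau$, and is close to $y^\sharp$ on $[\tau,T]$.
2. Put $I=(t_0,T]$ and $b^*=\chi(t)b^\flat$, where $\chi=1$ near $[0,t_0]$ and $\chi=0$ near $[\tau,T]$. Propositions 3.6 and 3.8 give a flow that satisfies (2.2), equals $y^\flat$ near $t=0$, and is as close to $y^\sharp$ in $C^{k+1}(\mathcal K)$ as we wish.
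3. Lemma 2.2 turns this flow into a smooth solution $(u,b)$ of (2.1). Its applied potential $a$ vanishes near $t=0$, and $\nabla\times a$ is a gradient.
4. Let $J_m$ be given by Lemma 2.3. By Lemma 2.1(3), for large $m$ these currents produce strong solutions $(u_m,b_m)$ converging to $(u,b)$ in $C([0,T];\mathsf V)$. By Lemma 2.1(2) and interpolation, they converge in $C^k(\overline\Omega\times[\tau,T])$. Also $\nabla\times NJ_m\to\nabla\times a$ smoothly on $\overline\Omega\times[0,T]$.

Joining this solution to the initial free part proves the theorem. ∎

### Proof of Theorem 1.1

Here the layers must be switched off before the final time. We first prove the following statement.

> **(★)** Let $0<\tau<T$. Let $(u^\flat,b^\flat)$ and $(u^\sharp,b^\sharp)$ be smooth free solutions on $[0,\tau]$ and $[0,T]$, respectively. There are coil currents, vanishing near $t=T$, whose solutions starting from $(u^\flat,b^\flat)(0)$ are strong on $[0,T]$ and end arbitrarily close to $(u^\sharp,b^\sharp)(T)$ in $\mathsf V$.

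Let $y^\flat,y^\sharp$ be the free flows, and fix times $\tau<s_1<s_2<s_3<s_4<T$. In the steps below, "close" means as close as we wish in any prescribed $C^k$ norm, up to $\Gamma$.

1. Lemma 3.1 gives a flow equal to $y^\flat$ near some interval $[0,t_0]$ and close to $y^\sharp$ on $[\tau,T]$. By Corollary 3.3, we may assume that its traces $(u,B_{\tan})$ are those of $y^\sharp$ for $t\ge s_1$.
2. Apply Proposition 3.6 with $I=(t_0,s_2)$. The new flow has $u\cdot n=0$ and is close to $y^\sharp$ on $[s_2,T]$.
3. Apply Corollary 3.3 on $[s_2,T]$. This preserves $u\cdot n=0$ and closeness on $[s_2,T]$. It restores the traces of $y^\sharp$ for $t\ge s_3$.
4. Apply Proposition 3.8 with $I=(t_0,s_4)$ and $b^*=\chi b^\flat+(1-\chi)b^\sharp$, where $\chi$ is as in the previous proof. The new flow satisfies (2.2), equals $y^\flat$ near $t=0$, and is close to $y^\sharp$ on $[s_4,T]$.
5. Lemma 2.2 gives a smooth solution $(u,b)$ of (2.1). At time $s_4$ it is close to $(u^\sharp,b^\sharp)$ in $\mathsf V$. Since $A^\sharp=Nj^\sharp$, the potential
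$$
a=(A-A^\sharp)-N(j-j^\sharp)
$$
is close to zero on $[s_4,T]$.
6. Multiply $a$ by a fixed time cutoff equal to $1$ near $[0,s_4]$ and to $0$ near $T$. Apply Lemma 2.1(3) on $[s_4,T]$, around the fixed solution $(u^\sharp,b^\sharp)$. The solution with the truncated potential is strong and ends close to $(u^\sharp,b^\sharp)(T)$ in $\mathsf V$.
7. Approximate the truncated potential by Lemma 2.3, and apply Lemma 2.1(3) on $[0,T]$. Since $J(T)=0$, we have $B(T)=b(T)$.

This proves (★).

Now let the data of Theorem 1.1 be given. Choose an element of $\mathsf V$ near $(u_1,B_1)$ and let it evolve freely for a short time. After a time shift, we obtain a smooth free solution on an interval $[T',T]$, with $T'>T/2$, whose final state is within $\varepsilon/4$ of $(u_1,B_1)$ in $\mathsf H$.

A free Leray–Hopf solution starting from $(u_0,B_0)$ is smooth on some interval $[t_1,t_2]\subset(T',T)$. Follow it until $t_1$, and then apply (★) on $[t_1,T]$. This proves the first assertion.

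If $(u_0,B_0)\in\mathsf V$, the free solution is initially strong. Apply (★) with the target solution $0$ to make the state at time $T/2$ small in $\mathsf V$. By Lemma 2.1(3), its free continuation is strong up to time $T$. The preceding argument, applied to this continuation, gives a controlled solution that is strong on $[0,T]$. It is unique by Lemma 2.1(1). ∎

## Appendix A. Boundary layer estimates

Let $H^l_\gamma$ be the space of functions $Y(\theta,Z)$ with $e^{\gamma Z}Y\in H^l$. Then $\mathcal S$ is the intersection of these spaces over all $l$ and all $\gamma\in(0,1)$.

*Proof of Lemma 3.4.* Expand in Fourier series in $\theta$. For the mean, incompressibility and decay give $\langle U_3\rangle=0$. The other equations are

$$
-\nu\,\partial_Z^2\langle U_{\tan}\rangle=\langle F_{\tan}\rangle,\qquad\partial_Z\langle P\rangle=\langle F_3\rangle,\qquad-\eta\,\partial_Z^2\langle W\rangle=\langle G\rangle .
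$$

They have unique decaying solutions, found by integration from infinity. This integration is bounded from $H^l_\gamma$ to $H^{l+1}_\gamma$ for $\gamma>0$.

For a mode $k\ne0$, we have a Dirichlet problem for the Stokes system. Since $H_1=-\partial_ZW_2$ and $H_2=\partial_ZW_1-\partial_\theta W_3$, we also have Neumann problems for $W_1,W_2$ and a Dirichlet problem for $W_3$. The energy identity gives uniqueness.

The characteristic exponents are $\pm|k|$, $\pm(k^2-ick/\nu)^{1/2}$ and $\pm(k^2-ick/\eta)^{1/2}$. Their real parts have modulus at least $|k|\ge1$. To solve in $H^l_\gamma$, extend the sources to $Z\in\mathbb R$ and invert the symbols at the shifted frequencies $(k,\xi+i\gamma)$. This is possible because

$$
\operatorname{Re}\big(k^2+(\xi+i\gamma)^2\big)\ge(1-\gamma^2)(k^2+\xi^2).
$$

Then correct the boundary values by decaying homogeneous solutions. The elliptic boundary estimates are uniform in $k$ by scaling, since $c\,\partial_\theta$ is of lower order. For $l\ge0$ and $0<\gamma<1$ we obtain

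$$
\|(U,W)\|_{H^{l+2}_\gamma}+\|P\|_{H^{l+1}_\gamma}\le C\Big(\|(F,G)\|_{H^l_\gamma}+\|(\mathfrak u,\mathfrak h)\|_{H^{l+2}}\Big).\tag{A.1}
$$

The lemma follows. ∎

*Proof of Lemma 3.5.* Solve the Stokes part of (3.4) with $c=0$ and

$$
F=-\nabla_c\cdot(U^0\otimes U^0),\qquad\mathfrak u=\alpha\sin\theta\,e_1+\beta\cos\theta\,e_2 .
$$

For $l\ge2$, the product of two elements of $H^l_{1/2}$ belongs to $H^l_\gamma$ for every $\gamma\le1$. By (A.1) and the implicit function theorem, there is a unique small solution in $H^2_{1/2}$ for small $(\alpha,\beta)$. It depends smoothly on the parameters and has norm $O(|\alpha|+|\beta|)$. Sobolev embedding gives $\sup Z|U^0|\le\kappa_0$ if $\alpha_0$ is small.

The product rule and (A.1) improve both regularity and decay. They show that the solution and all its parameter derivatives lie in $\mathcal S$. The terms (3.5) are small perturbations in $H^2_{1/2}$, so the modified linear problem is solved by a Neumann series. The same bootstrap applies to it.

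It remains to compute the flux. The system for $(U^0_1,U^0_3,P^0)$ does not involve $\beta$. It is invariant under $\theta\mapsto-\theta$, $U_1\mapsto-U_1$. By uniqueness, $U^0_1$ is odd in $\theta$, so $\langle U^0_1\rangle=0$.

The component $U^0_2$ solves a linear advection–diffusion equation and is proportional to $\beta$. The flux therefore has the form $\beta\kappa(\alpha)e_2$. Solving the linearized problems gives

$$
\begin{aligned}
U^0_1&=\alpha(1-Z)e^{-Z}\sin\theta+O(\alpha^2),\\
U^0_3&=-\alpha Ze^{-Z}\cos\theta+O(\alpha^2),\\
U^0_2&=\beta\big(e^{-Z}\cos\theta+O(\alpha)\big),
\end{aligned}
$$

with errors in $H^2_{1/2}$. The mean of the equation for $U_2^0$ yields $\nu\,\partial_Z\langle U^0_2\rangle=\langle U^0_3U^0_2\rangle$. Consequently,

$$
\int_0^\infty\langle U^0_2\rangle\,dZ=-\frac1\nu\int_0^\infty Z\langle U^0_3U^0_2\rangle\,dZ=\frac{\alpha\beta}{2\nu}\int_0^\infty Z^2e^{-2Z}\,dZ+\beta\,O(\alpha^2).
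$$

Thus $\kappa(\alpha)=\alpha/(8\nu)+O(\alpha^2)$, which is positive at $\alpha_0$ when $\alpha_0$ is small. ∎

## Appendix B. Proof of Lemma 2.1

We check that (2.1) has the structure on which the classical theory [24, 27] rests.

**Functional setting.** The space $V$ is dense in $X$. To see this, pull back $b\in X$, as a one-form, by diffeomorphisms close to the identity that move the support of its curl into the interior of $\Omega$. Then mollify and apply the Leray projector $\mathbb P$ of $\mathbb R^3$. The embedding $V\subset X$ is compact, because $|\nabla\times Nj|\le C\|j\|_{L^2}|x|^{-2}$ for large $|x|$.

Let $\mathcal A$ be the nonnegative self-adjoint operator on $\mathsf H$ associated with the form $\nu\|\nabla u\|^2+\eta\|\nabla\times b\|^2$ on $\mathsf V$. For $g\in H^1(\Omega)$, define $\Pi g\in X$ by

$$
\int_{\mathbb R^3}\Pi g\cdot\zeta=\int_\Omega g\cdot(\nabla\times\zeta)\qquad(\zeta\in V).
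$$

Extending $g$ to $\mathbb R^3$ shows that $\|\Pi g\|_{L^2}\le C\|g\|_{H^1(\Omega)}$. Testing with $\zeta=\mathbb P\xi$, $\xi\in C_c^\infty(\Omega)$, shows that $\Pi g=\nabla\times g$ in $\Omega$.

With $v=(u,b)$, system (2.1) becomes $\dot v+\mathcal Av=\mathcal N(v,t)$. The magnetic component of $\mathcal N$ is $\Pi\big(u\times(b+\nabla\times a)-\partial_ta\big)$.

**Elliptic regularity.** Let $f$ be the magnetic component of $\mathcal Av$, and put $j=\nabla\times b$. The same test functions give $\eta\nabla\times j=f$ in $\Omega$. Since $j\in L^2_\sigma(\Omega)$, div–curl regularity [23] gives $j\in H^{l+1}(\Omega)$ whenever $f\in H^l(\Omega)$. Then $b=\nabla\times Nj\in H^{l+2}(\Omega)$. Together with Stokes regularity, this yields

$$
\|v\|_{H^{l+2}(\Omega)}\le C\big(\|\mathcal Av\|_{H^l(\Omega)}+\|v\|_{\mathsf V}\big).\tag{B.1}
$$

**The nonlinearity.** The quadratic part of $\mathcal N$ conserves energy, because

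$$
\big((\nabla\times b)\times B\big)\cdot u+(u\times B)\cdot(\nabla\times b)=0 .
$$

Its trilinear form involves only integrals over $\Omega$ and obeys the same Hölder estimates as the Navier–Stokes form. By the bound on $\Pi$, the associated symmetric bilinear map satisfies

$$
\|\mathcal N_2(v,v')\|_{\mathsf H}\le C\|v\|_{\mathsf V}\|v'\|_{\mathsf V}^{1/2}\|v'\|_{H^2(\Omega)}^{1/2}+C\|v'\|_{\mathsf V}\|v\|_{\mathsf V}^{1/2}\|v\|_{H^2(\Omega)}^{1/2}.\tag{B.2}
$$

The remaining terms of $\mathcal N$ are affine in $v$ and of first order. They are controlled by $\|a\|_{C^2}$.

**Conclusion.** The Galerkin method and the usual weak–strong uniqueness argument give part 1. For part 3, test the equation for the difference of two solutions with $1+\mathcal A$ applied to that difference. Then use (B.1), (B.2) and Grönwall's lemma.

For part 2, differentiate repeatedly in time and use the same estimate, with time weights vanishing at $t=0$. This bounds every time derivative in $L^2(\tau,T;H^2(\Omega))$. For $l\ge2$, $\mathcal N$ maps $H^l(\Omega)$ to $H^{l-1}(\Omega)$. Repeated use of (B.1) therefore gives all spatial derivatives, with the stated bounds. ∎
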